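\documentclass[a4paper,reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{times}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathcal F}
\DeclareMathOperator{\trop}{B}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\PG}{PG}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\GL}{GL}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{The Miyaoka--Yau inequality for tropical threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

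\begin{abstract}
We prove the Miyaoka--Yau inequality for all matroids of rank four, and hence for plane arrangements over arbitrary fields and for closed tropical threefolds. We show that a tropical threefold with non-zero Chern numbers which attains equality is a quotient of a Bruhat--Tits building.
\end{abstract}
\maketitle

\section{Introduction}

A complex projective manifold of dimension $n$ with ample canonical bundle satisfies the Miyaoka--Yau inequality
\begin{equation}\label{my}
n\,c_1^n\leq 2(n+1)\,c_1^{n-2}c_2,
\end{equation}
and equality characterises quotients of the ball \cite{miyaoka,yau}. (All Chern classes in this paper are those of the cotangent bundle.) The logarithmic version of \eqref{my} proved in \cite{GT} applies to complex hyperplane arrangements; see \cite{dBP} for a weighted inequality. In positive characteristic \eqref{my} already fails for surfaces \cite{easton}.

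Chern classes of arbitrary matroids and of tropical manifolds were introduced in \cite{LRS1,LRS2}, so one can ask whether \eqref{my} holds for them. For $n=2$ the answer is yes. This was shown by Eterovi\'c, Figueroa and Urz\'ua \cite{EFU} for line arrangements over any field and by Mannino \cite{mannino} for all matroids of rank three, and it amounts to the theorem of de Bruijn and Erd\H{o}s. To our knowledge the question has remained open in every dimension $n\geq 3$. We answer it for $n=3$ by proving that each matroid of rank four satisfies
\[3\,c_1^3\leq 8\,c_1c_2\leq 48\,c_3,\]
and we determine the cases of equality. We know of no earlier proof of the second inequality even for complex arrangements.

Section \ref{section_prelim} collects the facts that we quote. In section \ref{section_flags} we express the Chern numbers of a matroid of rank four through the point-line geometries of its planes and of its contractions (proposition \ref{formulas}).

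In section \ref{section_linear} we bound the sum of the function $1/(k^2-k+1)$ over the point degrees of such a geometry from below, and its sum over the line sizes from above. These bounds are combined with an induction on the number of points in section \ref{section_main}. The outcome is the pair of inequalities above, with equality for a connected matroid only if it is a finite projective space (theorem \ref{maintheorem}). For $n\geq4$ we obtain $c_1^n\leq\frac83\,c_1^{n-2}c_2$ (corollary \ref{higher}); we do not reach the constant of \eqref{my} in these dimensions.

Section \ref{section_uniform} contains a tropical counterpart of Yau's uniformisation theorem. A closed tropical manifold of dimension $n=2$ or $3$ with $c_n\neq0$ and equality in \eqref{my} is covered by a Euclidean building of type $\tilde A_n$ (theorem \ref{uniform}).

\section{Preliminaries and notations}\label{section_prelim}

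\subsection{Matroids and linear spaces:}
Our matroids are finite and loopfree, and we refer to \cite{oxley} for the basic notions. All invariants below depend only on the lattice of flats, so we tacitly replace every matroid by its simplification. Flats of rank $1$, $2$ and $3$ are called points, lines and planes. The beta invariant
\[\beta(M)=(-1)^{\rk M}\sum_{F\text{ flat}}\mu(\emptyset,F)\rk F\]
is non-negative, and it is positive if and only if $M$ is connected \cite{crapo}. It equals $1$ in rank one, and $m-2$ for a line with $m$ points.

A \emph{linear space} is a simple matroid $\Lambda$ of rank three. We write $v(\Lambda)$, $b(\Lambda)$ and $I(\Lambda)$ for the numbers of its points, lines and incident point-line pairs. The \emph{degree} $r_p$ of a point $p$ is the number of lines through it. We have $\beta=I-b-2v+3$, and we set
\[\delta(\Lambda):=b(\Lambda)-v(\Lambda).\]
A \emph{near-pencil} is a linear space in which some line contains all points but one. By the theorem of de Bruijn and Erd\H{o}s \cite{dBE} we have $\delta(\Lambda)\geq0$, with equality exactly for near-pencils and projective planes. If $\Lambda$ is the union of two intersecting lines with $s$ and $t$ points, then $\delta(\Lambda)=(s-2)(t-2)$.

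If $M$ has rank four, then each plane $H$ is a linear space. So is the contraction $M/p$ by a point $p$: its points and lines are the lines and planes of $M$ through $p$. If all planes of $M$ are projective planes, then $M$ is a projective space $\PG(3,q)$ over a finite field, by the theorems of Veblen--Young and Wedderburn.

\subsection{Chow rings and Chern classes:}
Let $M$ be a matroid of rank $n+1$ on the set $E$. Its Chow ring $A(M)$ is the graded $\R$-algebra generated by classes $x_F$, one for each flat $F\neq\emptyset,E$. The relations say that $x_Fx_G=0$ for incomparable flats and that $\alpha:=\sum_{F\ni e}x_F$ does not depend on $e\in E$. The ring is spanned by the monomials $x_\F=x_{F_1}\cdots x_{F_j}$ of flags $\F=(\emptyset=F_0\subsetneq F_1\subsetneq\ldots\subsetneq F_{j+1}=E)$; we call $j$ the length of $\F$. It satisfies Poincar\'e duality for the degree map which takes the value $1$ on all flags of length $n$ \cite{AHK}.

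For each $F$ there is a ring homomorphism $\pi_F:A(M)\to A(M|F)\otimes A(M/F)$ with $\deg(x_F\xi)=\deg\pi_F(\xi)$ \cite[section 2]{BHMPW}. It maps $x_G$ to $x_G\otimes1$ if $G\subsetneq F$, to $1\otimes x_{G\setminus F}$ if $G\supsetneq F$, and to $0$ if $G$ and $F$ are incomparable. Moreover,
\[\pi_F(\alpha)=1\otimes\alpha,\qquad \pi_F(x_F)=-\alpha\otimes1-1\otimes\Bigl(\sum_Gx_G-\alpha\Bigr).\]

The \emph{Chern class} $c_k\in A^k(M)$ is determined by
\begin{equation}\label{chern}
\deg(c_k\,x_\F)=\prod_{i=0}^{n-k}\beta(M|F_{i+1}/F_i)\quad\text{for all flags $\F$ of length $n-k$}.
\end{equation}
It exists because the right hand side is a balanced weight; up to the sign $(-1)^k$ this is the Chern--Schwartz--MacPherson cycle of \cite{LRS1}. If $M$ comes from a hyperplane arrangement, then $c_k$ is the $k$-th Chern class of the logarithmic cotangent bundle of its wonderful compactification \cite{BEST}. We denote the degree of $c_1^{n-k}c_k$ by $c_1^{n-k}c_k(M)$. In particular, $c_n(M)=\beta(M)$.

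\subsection{Tropical manifolds:}
Let $u_F\in\R^E/\R(1,\ldots,1)$ be the indicator vector of $F$. The matroid fan $\trop(M)$ is the union of the unimodular cones spanned by $u_{F_1},\ldots,u_{F_j}$, where $\F$ runs through all flags. Its star at a relative interior point of such a cone is the fan of $\bigoplus_i M|F_{i+1}/F_i$. If $M$ has connected components $M_0,\ldots,M_k$, then $\trop(M)\cong\R^k\times\prod_i\trop(M_i)$, and its lineality space has dimension exactly $k$ (cf.\ \cite[section 2]{FR}).

A \emph{closed tropical manifold} of dimension $n$ is a compact connected Hausdorff space $X$ with an atlas whose charts are open subsets of $n$-dimensional matroid fans and whose transition maps are locally integer affine linear. Note that we do not allow points at infinity. Each $x\in X$ has a neighbourhood isomorphic to a neighbourhood of the origin in some fan $\trop(M_x)$. We call $x$ a \emph{vertex} if $M_x$ is connected. Vertices are isolated, and we set
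\[c_1^{n-k}c_k(X):=\sum_{x\text{ vertex}}c_1^{n-k}c_k(M_x).\]
The other points would contribute zero by lemma \ref{disconnected} below. Up to the sign $(-1)^n$ these are the intersection numbers of the Chern cycles of \cite{LRS2}, which do not depend on the choice of the matroids $M_x$.

\section{Chern numbers and flags}\label{section_flags}

In this section we turn the inequalities that we want to prove into statements about linear spaces.

\begin{lemma}\label{restriction}
Let $M$ be a matroid of rank $n+1$ and let $B$ be a basis of $M$. Then we have $\pi_F(c_k)=\sum_ic_i\otimes c_{k-i}$ for every flat $F\neq\emptyset,E$, and
\[c_1=\sum_F\rk(F)\,x_F-(n+1)\alpha=\sum_F(\rk F-|F\cap B|)\,x_F.\]
\end{lemma}
\begin{proof}
By \eqref{chern}, both sides of the first formula pair in the same way with all monomials $x_{\F'}\otimes x_{\F''}$ of complementary degree, so they agree by Poincar\'e duality.

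Let $\kappa=\sum_F\rk(F)x_F-(n+1)\alpha$. The formulas for $\pi_F$ give $\pi_F(\kappa)=\kappa\otimes1+1\otimes\kappa$. A flag $\F$ of length $n-1$ has one minor of rank two, say with $m$ points, and its other minors have rank one. Hence $\deg(\kappa x_\F)=m-2=\deg(c_1x_\F)$, and so $\kappa=c_1$. Finally, $(n+1)\alpha=\sum_{e\in B}\sum_{F\ni e}x_F$.
\end{proof}

For $\xi\in A^{n-1}(M)$ put $z_F=\deg(\xi x_F)$. The sum $\sum_{F\ni e}z_F$ does not depend on $e\in E$, and the lemma shows that
\begin{equation}\label{recursion}
\deg(c_1\xi)=\sum_F\rk(F)\,z_F-(n+1)\sum_{F\ni e}z_F.
\end{equation}

\begin{lemma}\label{disconnected}
If $M$ is disconnected, then all numbers $c_1^{n-k}c_k(M)$ vanish.
\end{lemma}
\begin{proof}
We have $c_n(M)=\beta(M)=0$. For $k<n$ we apply \eqref{recursion} to $\xi=c_1^{n-k-1}c_k$. By lemma \ref{restriction} and induction on the rank, $z_F=0$ unless $M|F$ and $M/F$ are both connected. This can only happen if $M$ has exactly two components and $F$ is one of them. In that case $z_F=z_{E\setminus F}$, since both equal $\deg(\alpha\xi)$. As $\rk F+\rk(E\setminus F)=n+1$, the right hand side of \eqref{recursion} is zero.
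\end{proof}

\begin{example}\label{rankthree}
For a linear space and $\xi=c_1$ we have $z_p=r_p-2$ and $z_L=|L|-2$, so that $\sum_{F\ni e}z_F=v-3$. This gives
\[c_1^2=3I-4b-5v+9\qquad\text{and}\qquad 3c_2-c_1^2=\delta,\]
which is the computation behind the results of \cite{EFU,mannino}.
\end{example}

\begin{proposition}\label{formulas}
For a matroid $M$ of rank four put $D(M):=8c_1c_2-3c_1^3$ and $D'(M):=6c_3-c_1c_2$. Then
\begin{align*}
D(M)&=\sum_p\bigl(9+5\delta(M/p)\bigr)-\sum_H\bigl(9-4\delta(H)\bigr),\\
D'(M)&=\sum_p\bigl(3+2\delta(M/p)\bigr)-\sum_H\bigl(3-\delta(H)\bigr),
\end{align*}
where $p$ runs through the points and $H$ through the planes of $M$.
\end{proposition}
\begin{proof}
Let $f_S$ be the number of flags whose set of ranks is $S\subseteq\{1,2,3\}$, and let $m_L$ be the number of planes containing the line $L$. By lemma \ref{restriction} the weights $z_F$ are as follows:
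\[\begin{array}{c|ccc}
\xi&z_p&z_L&z_H\\ \hline
c_2&\beta(M/p)&(|L|-2)(m_L-2)&\beta(H)\\
c_1^2&c_1^2(M/p)&2(|L|-2)(m_L-2)&c_1^2(H)
\end{array}\]
Fix a point $e$, let $v,b,I$ be the invariants of $M/e$ and put $J=\sum_{L\ni e}|L|\,m_L$. We have $\sum_{L\ni e}m_L=I$ and $\sum_{L\ni e}|L|=f_1+v-1$. As a line which misses $e$ lies in exactly one plane through $e$, we find
\begin{gather*}
\sum_{L\ni e}(|L|-2)(m_L-2)=J-2I+2v-2f_1+2,\qquad \sum_{H\ni e}v(H)=J-I+b,\\
\sum_{H\ni e}b(H)=I+f_2-v,\qquad \sum_{H\ni e}I(H)=J+f_{12}-f_1-v+1.
\end{gather*}
Therefore $\sum_{F\ni e}z_F$ equals $f_{12}-f_2-3f_1+6$ for $\xi=c_2$, and $3f_{12}-4f_2-7f_1+16$ for $\xi=c_1^2$. Now \eqref{recursion} and the definition of $\beta$ yield
\begin{align*}
c_1^3&=16f_{123}-25f_{12}-19f_{13}-20f_{23}+37f_1+32f_2+27f_3-64,\\
c_1c_2&=6f_{123}-10f_{12}-7f_{13}-7f_{23}+15f_1+12f_2+9f_3-24,\\
c_3&=f_{123}-2f_{12}-f_{13}-f_{23}+3f_1+2f_2+f_3-4.
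\end{align*}
It follows that
\begin{align*}
D&=4(f_{23}-f_{13})+5(f_{13}-f_{12})-9(f_3-f_1),\\
D'&=(f_{23}-f_{13})+2(f_{13}-f_{12})-3(f_3-f_1).
\end{align*}
This is the claim, since $\sum_H\delta(H)=f_{23}-f_{13}$ and $\sum_p\delta(M/p)=f_{13}-f_{12}$.
\end{proof}

\begin{example}
The triple $(c_1^3,c_1c_2,c_3)$ is $(1,1,1)$ for five general planes in $\mathbb P^3$, it is $(50,26,6)$ for the binary affine space of dimension three, and $(336,126,21)$ for $\PG(3,2)$. For every $\PG(3,q)$ we have $D=D'=0$, because all terms $\delta$ vanish and there are as many planes as points.
\end{example}

\section{Two inequalities for linear spaces}\label{section_linear}

By proposition \ref{formulas} we have to compare a sum over planes with a sum over points. We will spread the contribution of each plane over its points, using the function
\[\varphi(k):=\frac{1}{k^2-k+1}.\]
For a projective plane whose lines have $k$ points, this is the inverse of the number of points.

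\begin{lemma}\label{lower}
Every linear space satisfies $\sum_p\varphi(r_p)\geq1-\delta/3$, with strict inequality if $\delta>0$.
\end{lemma}
\begin{proof}
Two lines share at most one point, so $\sum_pr_p(r_p-1)\leq b(b-1)$. The Cauchy--Schwarz inequality gives
\[\sum_p\varphi(r_p)\geq\frac{v^2}{b^2-b+v}.\]
The right hand side is $1$ if $\delta=0$. If $\delta=1$, then $v\geq5$ and it is $v/(v+2)>2/3$. If $\delta=2$, then $v\geq4$ and it is $v^2/(v^2+4v+2)>1/3$. For $\delta\geq3$ there is nothing to prove.
\end{proof}

The bound in the other direction has some exceptions. Recall that the graphic matroid $M(K_4)$ has six points, four lines of size three and three pairwise disjoint lines of size two.

\begin{definition}
A linear space is \emph{exceptional} if it is a near-pencil, if it is $M(K_4)$, or if it has a line of size at least three which misses exactly two points.
\end{definition}

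\begin{lemma}\label{upper}
A linear space which is not exceptional satisfies
\[\sum_L9\varphi(|L|)\leq9+5\delta,\]
with strict inequality if $\delta>0$.
\end{lemma}
\begin{proof}
With $\gamma(k):=5-9\varphi(k)>0$ the inequality reads $\sum_L\gamma(|L|)\geq5v-9$. Let $L_0$ be a line of maximal size $k$ and let $w=v-k$.

If $k=2$, then $v\geq4$ and $\sum_L\gamma(|L|)=v(v-1)>5v-9$. So assume that $k\geq3$, and hence $w\geq3$. If $k=w=3$, then there are $t\leq3$ lines of size three, because $M(K_4)$ is excluded. In this case $\sum_L\gamma(|L|)=30-16t/7>21$.

For the remaining cases we use the lines which meet $L_0$, as in \cite{SK}. For $x\notin L_0$ put
\[s(x):=\sum_{L\ni x}\frac{\gamma(|L|)}{|L\setminus L_0|},\qquad\text{and let}\qquad c:=5k-14+9\varphi(k)>0.\]
Then $\sum_xs(x)=\sum_{L\neq L_0}\gamma(|L|)$ and $5v-9-\gamma(k)=5w+c$, so it suffices to show that
\begin{equation}\label{pointwise}
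s(x)\geq5+c/w.
\end{equation}
Let $j_1,\ldots,j_k$ be the numbers of points outside $L_0$ on the $k$ lines which join $x$ to $L_0$. With $a(j):=\gamma(j+1)/j$ we have
\[1\leq j_i\leq k-1,\qquad\sum_i(j_i-1)\leq w-1,\qquad s(x)\geq\sum_ia(j_i).\]
The first values of $a$ are $2,\frac{13}7,\frac{56}{39},\frac87$. We claim that
\begin{equation}\label{slopes}
a(j)-a(j+1)>\frac{5}{2(j+1)^2}\ \text{ for }j\geq2,\qquad a(j)\geq2-\frac27(j-1)\ \text{ for }j\geq1.
\end{equation}
For $j\leq3$ this can be read off from the listed values. For $j\geq4$ we have
\[a(j)-a(j+1)>\frac5{j(j+1)}-\frac9{j^2(j+1)}\geq\frac{11}{4j(j+1)},\qquad a(j)\geq\frac{\gamma(5)}j=\frac{32}{7j}\geq\frac{16-2j}7.\]
In particular $a$ is strictly decreasing. Put $w_0:=(k-1)^2$; a direct computation shows that $k\,a(k-1)=5+c/w_0$. We distinguish three cases.

\begin{itemize}
\item $w\geq w_0$: Here $s(x)\geq k\,a(k-1)\geq5+c/w$. If equality holds for all $x$, then $w=w_0$, and every line meets $L_0$ and has $k$ points. Thus $b=1+kw/(k-1)=v$.

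\item $2k<w<w_0$: This forces $k\geq5$. As $c<5(k-1)$, the number $c/(ww_0)$ is smaller than both $5/(2w_0)$ and $1/7$. By \eqref{slopes} it is therefore smaller than $a(j)-a(j+1)$ for $1\leq j\leq k-2$. Since $\sum_i(k-1-j_i)\geq w_0-w>0$, we obtain
\[s(x)>k\,a(k-1)+(w_0-w)\frac c{ww_0}=5+\frac cw.\]

\item $3\leq w\leq2k$ and $k\geq4$: Now $c<5k-13$, so \eqref{slopes} gives
\[s(x)-5-\frac cw>2k-5-\frac27(w-1)-\frac{5k-13}w.\]
The right hand side is concave in $w$. Its values at $w=3$ and $w=2k$ are
\[\frac{7k-26}{21}\qquad\text{and}\qquad\frac{10k-33}7-\frac52+\frac{13}{2k}.\]
Both are increasing for $k\geq4$ and positive for $k=4$.
\end{itemize}
This proves \eqref{pointwise} together with the statement about equality.
\end{proof}

\begin{notation}\label{twooff}
Suppose that a line $L_0$ of size $k\geq3$ misses exactly two points $x,y$. Let $L_1$ be the line through $x$ and $y$, let $Z=L_0\setminus L_1$ and $\rho=|Z|\geq2$. Apart from $L_0$ and $L_1$, the only lines are the $2\rho$ pairs $\{x,z\}$ and $\{y,z\}$ with $z\in Z$. Either $|L_1|=3$ and $\delta=\rho-1$, or $|L_1|=2$ and $\delta=\rho=k$.
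\end{notation}

\begin{corollary}\label{weakupper}
A linear space which is not a near-pencil satisfies $\sum_L3\varphi(|L|)\leq3+2\delta$, with strict inequality if $\delta>0$.
\end{corollary}
\begin{proof}
By lemma \ref{upper} only exceptional spaces need to be checked. For $M(K_4)$ the sum is $33/7<5$. In the situation of notation \ref{twooff} it is at most $2\rho+6/7<2\rho+1$ if $|L_1|=3$, and at most $2\rho+10/7<2\rho+3$ if $|L_1|=2$.
\end{proof}

\section{The Miyaoka--Yau inequality}\label{section_main}

The goal of this section is the following theorem.

\begin{theorem}\label{maintheorem}
Every matroid $M$ of rank four satisfies
\[3\,c_1^3(M)\leq8\,c_1c_2(M)\leq48\,c_3(M).\]
Each of the two inequalities is an equality if and only if $M$ is disconnected or its simplification is $\PG(3,q)$ for some prime power $q$.
\end{theorem}

We first deal with near-pencils.

\begin{lemma}\label{pencil}
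Let $M$ be connected of rank four. If $M/e$ is a near-pencil for some point $e$, then $D(M)>0$ and $D'(M)>0$.
\end{lemma}
\begin{proof}
The ground set is the union of a plane $H_0$ and a line $L$ with $H_0\cap L=\{e\}$. Since $M$ is connected, it is covered neither by a plane and a point nor by two lines. Hence $t:=|L|-2$ is positive and $H_0$ is not a near-pencil. Let $v,b,I,\delta,\beta$ be the invariants of $H_0$, so that $\beta>0$, and let $r_z$ denote degrees in $H_0$.

The planes of $M$ are $H_0$, the sets $L\cup\ell$ for the lines $\ell$ of $H_0$ through $e$, and the near-pencils $\{y\}\cup\ell$ for $y\in L\setminus\{e\}$ and the other lines $\ell$ of $H_0$. We have $M/y\cong H_0$ for $y\in L\setminus\{e\}$. For $z\in H_0\setminus\{e\}$, the space $M/z$ is the union of two intersecting lines with $r_z$ and $t+2$ points. This gives
\begin{align*}
f_3-f_1&=\delta+t(b-r_e-1),\\
\textstyle\sum_H\delta(H)&=\delta+t(v-r_e-1)=f_3-f_1-t\delta,\\
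\textstyle\sum_p\delta(M/p)&=(t+1)\delta+t(I-r_e-2v+2)=f_3-f_1+t(\beta+\delta).
\end{align*}
By proposition \ref{formulas} we conclude that $D=t(5\beta+\delta)$ and $D'=t(2\beta+\delta)$.
\end{proof}

\begin{definition}
Let $p$ be a point of a plane $H$. We denote by $k(p,H)$ the number of lines $L$ with $p\in L\subset H$. We call $p$ a \emph{centre} of $H$ if $H$ is the union of two lines through $p$ which both have at least three points. The \emph{share} of $p$ in $H$ is
\[\omega(p,H):=\begin{cases}9\varphi(k(p,H))-1=2,&\text{if $p$ is a centre of $H$,}\\ 9\varphi(k(p,H)),&\text{otherwise.}\end{cases}\]
\end{definition}

The number $k(p,H)$ is both the degree of $p$ in $H$ and the size of the line $H$ of $M/p$; this is what links the two bounds of section \ref{section_linear}. A plane has at most one centre, and if it has one, then $\delta(H)\geq1$. Lemma \ref{lower} therefore implies that
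\begin{equation}\label{planebound}
\sum_{p\in H}\omega(p,H)\geq9-4\delta(H),\quad\text{with strict inequality if }\delta(H)>0.
\end{equation}
A point may receive more than its own contribution to $D$, but then it can be deleted:

\begin{proposition}\label{dichotomy}
Let $M$ be simple and connected of rank four, and let $e$ be a point such that $M/e$ is not a near-pencil. Then at least one of the following holds:
\begin{enumerate}
\item $\sum_{H\ni e}\omega(e,H)\leq9+5\delta(M/e)$, with strict inequality if $\delta(M/e)>0$.
\item $D(M)>D(M\setminus e)$.
\end{enumerate}
\end{proposition}

We postpone the proof and first deduce the theorem.

\begin{proof}[Proof of theorem \ref{maintheorem}]
We know that $D$ and $D'$ vanish for disconnected matroids and for $\PG(3,q)$. In view of lemma \ref{pencil} we may assume that $M$ is simple and connected and that no $M/p$ is a near-pencil.

Lemma \ref{lower} and corollary \ref{weakupper} give
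\[\sum_H\bigl(3-\delta(H)\bigr)\leq\sum_{H}\sum_{p\in H}3\varphi(k(p,H))\leq\sum_p\bigl(3+2\delta(M/p)\bigr),\]
so $D'(M)\geq0$ by proposition \ref{formulas}.

For $D$ we use induction on the number of points. If some point $e$ satisfies (2) of proposition \ref{dichotomy}, then $D(M)>D(M\setminus e)\geq0$. Otherwise all points satisfy (1), and \eqref{planebound} gives
\[\sum_H\bigl(9-4\delta(H)\bigr)\leq\sum_H\sum_{p\in H}\omega(p,H)\leq\sum_p\bigl(9+5\delta(M/p)\bigr),\]
so $D(M)\geq0$.

If $D(M)=0$ or $D'(M)=0$, the strictness statements show that all $\delta(M/p)$ and all $\delta(H)$ vanish. Then each $M/p$ is a projective plane, so $k(p,H)\geq3$ for all $p\in H$. Hence no plane is a near-pencil. All planes are thus projective planes, and $M$ is a projective space.
\end{proof}

For the proof of proposition \ref{dichotomy} we need to know how $D$ changes under deletion.

\begin{notation}
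Fix a point $e$ of $M$. A line through $e$ is \emph{short} if it has two points, and \emph{long} otherwise. We use the same words for the corresponding points of $M/e$. Let $\theta$ be the number of short lines, and $\theta_H$ the number of those contained in the plane $H\ni e$. We call $H$ \emph{conical} if $H\setminus\{e\}$ is a line, in which case $\theta_H=k(e,H)$. We set
\[\lambda_H:=\begin{cases}5\theta_H-9,&\text{if $H$ is conical,}\\4\theta_H-4,&\text{otherwise.}\end{cases}\]
\end{notation}

\begin{lemma}\label{deletion}
If $M$ is simple of rank four and $e$ is not a coloop, then
\[D(M)-D(M\setminus e)=9+5\delta(M/e)-5\theta+\sum_{H\ni e}\lambda_H.\]
\end{lemma}
\begin{proof}
We compare the terms in proposition \ref{formulas}. The point $e$ accounts for $9+5\delta(M/e)$. Planes which miss $e$ do not change. A conical plane is a near-pencil and disappears, which accounts for $-9$. Any other plane $H\ni e$ loses one point and $\theta_H$ lines, which accounts for $4(\theta_H-1)$.

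Now let $p\neq e$. If the line through $e$ and $p$ is long, then the linear space $M/p$ does not change. If it is short, then $M/p$ loses one point, and it loses one line for each conical plane containing $p$. Summed over $p$, this accounts for $5\sum_{H\text{ conical}}\theta_H-5\theta$.
\end{proof}

\begin{proof}[Proof of proposition \ref{dichotomy}]
Write $\delta=\delta(M/e)$ and $\Delta=D(M)-D(M\setminus e)$. We regard planes through $e$ as lines of $M/e$. The point $e$ is a centre of exactly those which consist of two long points, and those which consist of two short points are conical. If $M/e$ is not exceptional, then (1) holds by lemma \ref{upper}. Two cases remain.

Suppose that $M/e\cong M(K_4)$, so that $\delta=1$. If some line of size two consists of long points, then the shares of $e$ add up to at most $4\cdot\frac97+8<14$, and (1) holds. Otherwise $\theta\geq3$, and exactly $\theta-3$ lines of size two are conical. Each point lies on two lines of size three, so at most $2\theta/3$ of these are conical. As $\sum_H\theta_H=3\theta$, lemma \ref{deletion} gives
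\[\Delta\geq14-5\theta+(12\theta-28)-3(\theta-3)-2\cdot\frac{2\theta}3=\frac{8\theta}3-5>0.\]

Now suppose that $M/e$ is as in notation \ref{twooff}. Let $u\in\{0,1,2\}$ be the number of long points among $x,y$, and let $\sigma$ be the number of long points in $Z$. The shares of $e$ in the lines $\{x,z\},\{y,z\}$ add up to $6\rho-u\sigma$. Its share in $L_0$ is at most $9/7$. Its share in $L_1$ is $9/7$ if $|L_1|=3$ and at most $3$ if $|L_1|=2$, while $9+5\delta$ equals $5\rho+4$ and $5\rho+9$ respectively. Hence (1) holds if $u\sigma\geq\rho-1$, and we may assume that
\[u\sigma\leq\rho-2.\]

Put $\varepsilon=1$ if $L_1$ meets $L_0$ in a short point, and $\varepsilon=0$ otherwise. Then $\theta_{L_0}=\rho-\sigma+\varepsilon$ and $\theta=\theta_{L_0}+2-u$. Since $|L_0|\geq3$, we have $\lambda_{L_0}\geq4\theta_{L_0}-6$. The values of $\lambda$ on $\{x,z\}$ and $\{y,z\}$ add up to $2-u$ if $z$ is short, and to $-4u$ if $z$ is long. Lemma \ref{deletion} thus gives
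\[\Delta\geq5\delta+5u-7+(1-u)(\rho-\sigma)-4u\sigma+(\lambda_{L_1}-\varepsilon).\]
If $u\geq1$, then $L_1$ is not conical, so $\lambda_{L_1}-\varepsilon\geq4-4u$. Using $\delta\geq\rho-1$ we obtain
\[\Delta\geq5(\rho-1)+5u-7-\rho-4(\rho-2)+4-4u=u>0.\]
If $u=0$, then $\Delta\geq5\delta-7+\lambda_{L_1}-\varepsilon$. For $|L_1|=2$ we have $\delta\geq3$ and $\lambda_{L_1}-\varepsilon=1$. For $|L_1|=3$ we have $\delta\geq1$ and $\lambda_{L_1}-\varepsilon\geq4$. In both cases $\Delta>0$.
\end{proof}

\begin{remark}
Let $Y$ be the wonderful compactification of an essential arrangement of planes in $\mathbb P^3$ over an arbitrary field. Theorem \ref{maintheorem} is then the logarithmic Miyaoka--Yau inequality for $Y$ and its boundary. It also bounds the log canonical volume $c_1^3$ by $16$ times the absolute value of the Euler characteristic of the complement. The arrangements of all planes defined over a finite field attain both bounds.
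\end{remark}

Restriction to three-dimensional strata gives a statement in all higher dimensions.

\begin{corollary}\label{higher}
Let $n\geq3$. Every matroid of rank $n+1$ and every closed tropical manifold of dimension $n$ satisfies
\[3\,c_1^n\leq8\,c_1^{n-2}c_2\leq48\,c_1^{n-3}c_3.\]
\end{corollary}
\begin{proof}
It suffices to treat matroids. Call $\xi\in A^k(M)$ effective if $\deg(\xi x_\F)\geq0$ for all flags $\F$ of length $n-k$. By lemma \ref{restriction}, the restriction of $c_1$ along a flag is the sum of the classes $c_1$ of its minors, and each of these is a non-negative combination of generators $x_G$. So if $\xi$ is effective, then so is $c_1\xi$. It remains to show that $8c_1c_2-3c_1^3$ and $6c_3-c_1c_2$ are effective.

Consider the minors of rank at least two of a flag of length $n-3$. If there is only one, it has rank four and theorem \ref{maintheorem} applies. If there are two, they are a linear space with invariants $\beta,\delta$ and a line with beta invariant $t\geq0$. By lemma \ref{restriction} and example \ref{rankthree} the two degrees are then $t(5\beta+\delta)$ and $t(2\beta+\delta)$. If there are three, they are lines, and the degrees are $6t$ and $3t$, where $t$ is the product of their beta invariants.
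\end{proof}

\section{Uniformisation}\label{section_uniform}

In the classical case, equality in \eqref{my} determines the universal cover. For tropical manifolds theorem \ref{maintheorem} only determines the fans at the vertices, and we now show that this forces the global structure.

Let $X$ be a closed tropical manifold. The points whose local fan has a lineality space of dimension $k$ form a $k$-dimensional integer affine manifold. We call its connected components the \emph{$k$-strata} of $X$. There are finitely many strata, and the $0$-strata are the vertices.

\begin{theorem}\label{uniform}
Let $X$ be a closed tropical manifold of dimension $n\in\{2,3\}$ with $c_n(X)\neq0$. Assume that equality holds in \eqref{my}, or that $n=3$ and $c_1c_2(X)=6c_3(X)$. Then all strata of $X$ are open simplices, and with this decomposition the universal cover of $X$ is a thick, locally finite Euclidean building of type $\tilde A_n$. For $n=3$ it is the Bruhat--Tits building of $\PGL_4$ over a non-archimedean local division algebra.
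\end{theorem}

From now on $X$ satisfies the assumptions of the theorem. It has a vertex because $c_n(X)\neq0$. By example \ref{rankthree} and theorem \ref{maintheorem}, the matroid at each vertex is a projective plane or a projective space. All minors $M|G/F$ of such a matroid are connected, so the strata of its fan are the relative interiors of the cones of flags.

At the other points, the local fan is either a product of a vector space and one-dimensional matroid fans, or it is $\R\times\trop(\Lambda)$ for a connected linear space $\Lambda$. The rays of $\trop(\Lambda)$ which are not strata belong to lines of size two or to points of degree two. Each of them is spanned by the sum of the generators of its two neighbours, and no two of them are adjacent because $\Lambda$ is not a near-pencil. Hence the strata of all local fans are relative interiors of convex cones.

We define the \emph{completion} $\overline\Sigma$ of a stratum $\Sigma$ by adding one point for each $x\notin\Sigma$ and each local branch of $\Sigma$ at $x$. It is a compact integer affine manifold with boundary, locally isomorphic to convex polyhedral cones. Its \emph{corners} are the points over vertices of $X$. By a \emph{standard simplex} we mean a positive real multiple of a unimodular lattice simplex.

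\begin{lemma}\label{triangles}
If the completion of a $2$-stratum has a corner, then it is a standard triangle.
\end{lemma}
\begin{proof}
The completion is locally a plane, a rational half-plane or a unimodular quadrant. Such a surface is the base of a closed almost toric four-manifold without nodal fibres. By the classification in \cite[table 1]{LS}, a base with a corner is a disc. Since its boundary is locally convex, the developing map identifies it with a convex polygon with unimodular corners.

Consider a side of this polygon with primitive direction $u$. Let $w$ and $w'$ be the primitive directions of the other sides leaving its initial and its final point. Then $w'=w-au$ for an integer $a$, the self-intersection number of the side in the associated toric surface. For a polygon with $k$ sides the numbers $a$ add up to $12-3k$ \cite[section 2.5]{fulton}. Summing over all sides of all these polygons, we get
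\begin{equation}\label{gaussbonnet}
\sum_{\text{sides}}(a-1)=\sum_{\text{polygons}}(12-4k).
\end{equation}

We compute the left hand side from the vertices. Let $F$ be a flat of the projective geometry at a vertex, say of order $q$. Let $d_F$ be the number of flats $G\neq\emptyset,F,E$ comparable with $F$. Counting incidences shows that their vectors $u_G$ add up to $e_Fu_F$, with the following values:
\[\begin{array}{c|cc|ccc}
&\multicolumn{2}{c|}{n=2}&\multicolumn{3}{c}{n=3}\\
F&\text{point}&\text{line}&\text{point}&\text{line}&\text{plane}\\ \hline
e_F&q&1&2q^2+q&q+1&q+2\\
d_F&q+1&q+1&2(q^2+q+1)&2(q+1)&2(q^2+q+1)
\end{array}\]
As there are equally many points and hyperplanes, we have $\sum_F(e_F-d_F/2)=0$.

A $1$-stratum which starts at a vertex also ends at a vertex. Let its two ends correspond to the flats $F$ and $F'$. Parallel transport along it identifies $u_{F'}$ with $-u_F$, and exactly $d_F=d_{F'}$ sides lie over it. Adding the equations $w'=w-au_F$ for these sides shows that their numbers $a$ add up to $e_F+e_{F'}$. Hence the left hand side of \eqref{gaussbonnet} is the sum of $\sum_F(e_F-d_F/2)$ over all vertices, which is zero. So all polygons are triangles, and a triangle with unimodular corners is standard.
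\end{proof}

The three-dimensional strata need an extra argument, since a compact affine manifold is not obviously complete. We use ellipsoids of constant volume in the manner of \cite{carriere}.

\begin{lemma}\label{simplices}
If the completion $C$ of a $3$-stratum has a corner, then it is a standard simplex.
\end{lemma}
\begin{proof}
By lemma \ref{triangles}, the three faces of $C$ at a corner develop onto three facets of a standard simplex $T\subset\R^3$. Exactly three faces meet at each corner of $C$, and all of them are standard triangles. So the three remaining edges bound one further face, which develops onto the fourth facet. We obtain a local isomorphism $\iota:N\to C$ on a neighbourhood $N$ of $\partial T$ in $T$, and $\partial T$ covers a component $S$ of $\partial C$. No non-trivial group of symmetries of $T$ acts freely on $\partial T$, so after shrinking $N$ we may assume that $\iota$ is an open embedding.

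Choose a linear function $h$ with distinct values at the vertices of $T$, and put $T_t=T\cap\{h<t\}$. For $t$ slightly larger than $\min_Th$, the map $\iota$ is defined on $T_t$. Let $t$ be the supremum of all values for which it continues to a local isomorphism $T_t\to C$. The continuation is unique, and it agrees with $\iota$ near $T_t\cap\partial T$, so we denote it by $\iota$ again. We claim that $t\geq\max_Th$.

Suppose not. Let $y$ be an interior point of $T$ with $h(y)=t$, and let $\gamma$ be a half-open segment in $T_t$ ending at $y$. We first show that $\iota(\gamma)$ converges in $C$. This is clear if it eventually stays in a compact subset of $\iota(N)$, where it is a linearly parametrised segment. Otherwise there are points $y_j\to y$ on $\gamma$ whose images converge to some $z\notin S$. Identify a neighbourhood of $z$ which misses $S$ with the intersection of a convex cone and the ball of radius $3\epsilon$ about $0$. For large $j$, the map $\iota$ is given near $y_j$ by an affine map $g_j$ with linear part in $\GL_3(\Z)$. Let $E_j$ be the preimage under $g_j$ of the open ball of radius $\epsilon$ about $\iota(y_j)$. It is an ellipsoid with centre $y_j$ whose volume does not depend on $j$.The locus in $E_j\cap T_t$ where $\iota$ is locally given by $g_j$ is open and closed, so it is all of this convex set. In particular $E_j\cap T_t$ misses $\partial T$. Therefore the half $E_j\cap\{h\leq h(y_j)\}$ is contained in $T$. The ellipsoids $E_j$ thus have bounded diameter and constant volume, so they contain balls of a fixed radius about their centres. It follows that $y\in E_j$ for large $j$, and $\iota(\gamma)$ converges.

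In a chart at the limit point, the same argument shows that $\iota$ is given by a single affine map on the part of $T_t$ near $y$. The convex cone which models $C$ at the limit point therefore contains a half-space. So either it is $\R^3$, or it is this half-space, bounded by the image of the plane $\{h=t\}$. Both alternatives are open conditions on $y$, and the first holds near $\partial T$. Hence it holds on the whole interior of the slice $T\cap\{h=t\}$. But then $\iota$ continues beyond this compact slice, a contradiction.

As $N$ contains the top vertex of $T$, we obtain a local isomorphism $T\to C$. It is a universal covering, and its deck group is trivial by Brouwer's fixed point theorem.
\end{proof}

\begin{proof}[Proof of theorem \ref{uniform}]
Let $Y\subseteq X$ be the union of the closures of all $n$-strata whose completion has a corner. These completions are simplices by lemmas \ref{triangles} and \ref{simplices}. The set $Y$ is closed and non-empty. It is also open, because every branch of an $n$-stratum along a face of such a simplex can be followed to a vertex of that face. Hence $Y=X$. So $X$ is glued from simplices, and the link of each vertex is the flag complex of a projective plane or space.

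If $n=2$, we make all triangles equilateral of the same size. If $n=3$, the link of an edge is either a complete bipartite graph or the incidence graph of a projective plane. We give the edge length $2$ in the first case and $\sqrt3$ in the second. Exactly one edge at each corner of a tetrahedron is of the first kind, namely the one which belongs to the line of the flag. So each tetrahedron has two opposite edges of length $2$, with dihedral angle $\pi/2$, and four edges of length $\sqrt3$, with dihedral angle $\pi/3$. It is thus an alcove of type $\tilde A_3$.

In both cases the link of each vertex is a spherical building of type $A_n$ with its standard metric, and hence a $\mathrm{CAT}(1)$ space. By the link condition and the Cartan--Hadamard theorem \cite[chapters II.4 and II.5]{BH}, the universal cover $\tilde X$ is a $\mathrm{CAT}(0)$ complex.

According to \cite{CL}, a piecewise Euclidean $\mathrm{CAT}(0)$ complex of dimension $n\geq2$ is a Euclidean building if each $(n-1)$-cell lies in at least two $n$-cells, all links of positive dimension are connected, and all one-dimensional links have diameter $\pi$. These conditions hold for $\tilde X$. It is locally finite, each $(n-1)$-simplex lies in at least three $n$-simplices, and the latter are alcoves of type $\tilde A_n$. The statement for $n=3$ now follows from Tits' classification of Euclidean buildings of dimension at least three \cite{tits}.
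\end{proof}

\begin{remark}
The assumptions of theorem \ref{uniform} can be met. The Bruhat--Tits building of $\PGL_{n+1}$ over a non-archimedean local field is an increasing union of tropical linear spaces \cite{JSY}. Its quotients by torsion-free cocompact lattices are closed tropical manifolds whose vertices all carry the matroid $\PG(n,q)$, where $q$ is the order of the residue field. For the varieties uniformised by Drinfeld's space, the corresponding proportionality of Chern numbers goes back to \cite{kurihara}. Whether \eqref{my} holds for all matroids when $n\geq4$ remains open.
\end{remark}

\begin{thebibliography}{BHMPW}

\bibitem[AHK]{AHK} K.~Adiprasito, J.~Huh and E.~Katz, \emph{Hodge theory for combinatorial geometries}, Ann.\ of Math.\ \textbf{188} (2018), 381--452.

\bibitem[BEST]{BEST} A.~Berget, C.~Eur, H.~Spink and D.~Tseng, \emph{Tautological classes of matroids}, Invent.\ Math.\ \textbf{233} (2023), 951--1039.

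\bibitem[BHMPW]{BHMPW} T.~Braden, J.~Huh, J.~Matherne, N.~Proudfoot and B.~Wang, \emph{A semi-small decomposition of the Chow ring of a matroid}, Adv.\ Math.\ \textbf{409} (2022), 108646.

\bibitem[BH]{BH} M.~Bridson and A.~Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem[Ca]{carriere} Y.~Carri\`ere, \emph{Autour de la conjecture de L.~Markus sur les vari\'et\'es affines}, Invent.\ Math.\ \textbf{95} (1989), 615--628.

\bibitem[CL]{CL} R.~Charney and A.~Lytchak, \emph{Metric characterizations of spherical and Euclidean buildings}, Geom.\ Topol.\ \textbf{5} (2001), 521--550.

\bibitem[Cr]{crapo} H.~Crapo, \emph{A higher invariant for matroids}, J.\ Combin.\ Theory \textbf{2} (1967), 406--417.

\bibitem[dBP]{dBP} M.~de Borbon and D.~Panov, \emph{A Miyaoka--Yau inequality for hyperplane arrangements}, arXiv:2411.09573.

\bibitem[dBE]{dBE} N.~G.~de Bruijn and P.~Erd\H{o}s, \emph{On a combinatorial problem}, Indag.\ Math.\ \textbf{10} (1948), 421--423.

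\bibitem[Ea]{easton} R.~Easton, \emph{Surfaces violating Bogomolov--Miyaoka--Yau in positive characteristic}, Proc.\ Amer.\ Math.\ Soc.\ \textbf{136} (2008), 2271--2278.

\bibitem[EFU]{EFU} S.~Eterovi\'c, F.~Figueroa and G.~Urz\'ua, \emph{On the geography of line arrangements}, Adv.\ Geom.\ \textbf{22} (2022), 269--276.

\bibitem[FR]{FR} G.~Fran\c{c}ois and J.~Rau, \emph{The diagonal of tropical matroid varieties and cycle intersections}, Collect.\ Math.\ \textbf{64} (2013), 185--210.

\bibitem[Fu]{fulton} W.~Fulton, \emph{Introduction to toric varieties}, Princeton University Press, 1993.

\bibitem[GT]{GT} H.~Guenancia and B.~Taji, \emph{Orbifold stability and Miyaoka--Yau inequality for minimal pairs}, Geom.\ Topol.\ \textbf{26} (2022), 1435--1482.

\bibitem[JSY]{JSY} M.~Joswig, B.~Sturmfels and J.~Yu, \emph{Affine buildings and tropical convexity}, Albanian J.\ Math.\ \textbf{1} (2007), 187--211.

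\bibitem[Ku]{kurihara} A.~Kurihara, \emph{Construction of $p$-adic unit balls and the Hirzebruch proportionality}, Amer.\ J.\ Math.\ \textbf{102} (1980), 565--648.

\bibitem[LS]{LS} N.~C.~Leung and M.~Symington, \emph{Almost toric symplectic four-manifolds}, J.\ Symplectic Geom.\ \textbf{8} (2010), 143--187.

\bibitem[LRS1]{LRS1} L.~L\'opez de Medrano, F.~Rinc\'on and K.~Shaw, \emph{Chern--Schwartz--MacPherson cycles of matroids}, Proc.\ Lond.\ Math.\ Soc.\ \textbf{120} (2020), 1--27.

\bibitem[LRS2]{LRS2} L.~L\'opez de Medrano, F.~Rinc\'on and K.~Shaw, \emph{Chern classes of tropical manifolds}, arXiv:2309.00229.

\bibitem[Ma]{mannino} E.~Mannino, \emph{Chern numbers of matroids}, arXiv:2310.01956.

\bibitem[Mi]{miyaoka} Y.~Miyaoka, \emph{On the Chern numbers of surfaces of general type}, Invent.\ Math.\ \textbf{42} (1977), 225--237.

\bibitem[Ox]{oxley} J.~Oxley, \emph{Matroid theory}, second edition, Oxford University Press, 2011.

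\bibitem[SK]{SK} R.~G.~Stanton and J.~G.~Kalbfleisch, \emph{The $\lambda$-$\mu$ problem: $\lambda=1$ and $\mu=3$}, Proc.\ Second Chapel Hill Conference on Combinatorial Mathematics and its Applications, 1970, 451--462.

\bibitem[Ti]{tits} J.~Tits, \emph{Immeubles de type affine}, Buildings and the geometry of diagrams, Lecture Notes in Math.\ \textbf{1181}, Springer, 1986, 159--190.

\bibitem[Ya]{yau} S.-T.~Yau, \emph{Calabi's conjecture and some new results in algebraic geometry}, Proc.\ Nat.\ Acad.\ Sci.\ U.S.A.\ \textbf{74} (1977), 1798--1799.

\end{thebibliography}
\end{document}
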